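\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Terrain Visibility Graphs: Logarithmic Labels are Not Enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks how compactly the visibility graph of a terrain or a simple polygon can be represented. An adjacency labeling gives each vertex a bit string, so that the strings of two vertices alone tell whether they see each other. The induced subgraphs of terrain visibility graphs form a hereditary class with only $2^{O(n\log n)}$ graphs on $n$ vertices, so counting leaves room for labels of $O(\log n)$ bits. We prove that such labels do not exist: terrains require $\Omega(\log^2 n/\log\log n)$ bits. This is nearly tight, since $O(\log^2 n)$ bits suffice for every simple polygon. Terrains therefore give an explicit, geometric counterexample to the Implicit Graph Conjecture, which Hatami and Hatami refuted by a random construction. We also prove that the worst-case size of a smallest clique cover of a polygon visibility graph is $\Theta(n\log^2 n)$. This closes the gap between $\Omega(n\log n)$ and $O(n\log^3 n)$ left by Agarwal, Alon, Aronov, and Suri in 1994.
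\end{abstract}

\section{Introduction}

Many geometric algorithms, from motion planning to guard placement, begin by working out which points can see one another. Let $P$ be a simple polygon with vertices $p_0,\ldots,p_{n-1}$ in counter-clockwise order. Two points \emph{see} each other if the segment between them is contained in $P$. The \emph{visibility graph} (VG) of $P$ has vertex set $\{0,\ldots,n-1\}$, and $\{i,j\}$ is an edge when $p_i$ sees $p_j$.

A VG can have quadratically many edges, yet it comes from only $n$ points. One would like a representation that is about as small as the polygon and from which visibility can be read directly. Two such representations have been studied. In an \emph{adjacency labeling}, each vertex stores a short string, and two strings determine whether their owners are adjacent. In a \emph{clique cover}, the graph is written as a union of cliques and complete bipartite graphs (bicliques), and the \emph{size} of the cover is the sum of their numbers of vertices. We determine the cost of the first up to a factor of $\log\log n$, and the cost of the second up to a constant. All logarithms written $\log$ are binary.

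\subsection{Previous work}

The search for the combinatorial structure of VGs goes back to the necessary conditions of Ghosh~\cite{Ghosh88} in 1988. In 1994, Agarwal, Alon, Aronov, and Suri~\cite{AAAS} asked whether VGs can be represented compactly. They showed that the VG of a simple polygon has a clique cover of size $O(n\log^3 n)$, and that size $\Omega(n\log n)$ is sometimes needed. Cardinal and Yuditsky~\cite{CY} gave a combinatorial proof of the $O(n\log^3 n)$ bound for the terrain-like graphs defined below. Cardinal and Sharir~\cite{CS} obtained adjacency labels of $O(\log^3 n)$ bits for polygon VGs. We know of no earlier lower bound on these labels beyond $\Omega(\log n)$.

\subsection{Implicit representations}

An \emph{$\ell$-bit labeling scheme} for a family of $n$-vertex graphs consists of one decoding function $D:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$ and, for each graph of the family, an assignment of $\ell$-bit labels to its vertices. Two distinct vertices must be adjacent exactly when $D$ maps their labels to $1$. No limit is placed on the time needed to compute the labels or $D$. A class has an \emph{implicit representation} if $\ell=O(\log n)$ is possible for its $n$-vertex members.

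A class with an implicit representation is \emph{factorial}, by which we mean that it has at most $2^{O(n\log n)}$ graphs on a given set of $n$ vertices. In 1988, Kannan, Naor, and Rudich~\cite{KNR} asked whether the converse holds for \emph{hereditary} classes, those closed under taking induced subgraphs. A positive answer became known as the Implicit Graph Conjecture; see the book of Spinrad~\cite{Spinrad}. It stood for more than thirty years, until Hatami and Hatami~\cite{HH} refuted it. Bonnet et al.~\cite{BDSZZ} then refuted it for classes closed under all subgraphs. Both proofs generate a class from random graphs and show by counting that no decoder serves it. They do not apply to any class that is given in advance.

\subsection{The visibility graphs of terrains}

A \emph{terrain} is a polygonal chain whose vertices $p_0,\ldots,p_{n-1}$ have increasing $x$-coordinates. Two of its vertices see each other if every vertex between them is strictly below the segment that joins them. Joining both ends of a terrain to one very high point gives a simple polygon, and our lower bounds pass from terrains to polygons in this way.

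The VG of a terrain has the following property~\cite{AEK,ES}.
\begin{itemize}
\item \textbf{X-property:} if $a<b<c<d$ and both $\{a,c\}$ and $\{b,d\}$ are edges, then so is $\{a,d\}$.
\end{itemize}
A graph is \emph{terrain-like} if some ordering of its vertices has the X-property. This class is hereditary. It is also factorial: Froese and Renken~\cite{FR} showed that the ordered graphs with the X-property are counted by the median Genocchi numbers. We include a short proof of the bound we need in Lemma~\ref{lem:count}.

\subsection{Persistent graphs and the weak X-property}

An ordered graph with the X-property is \emph{persistent} if consecutive vertices are adjacent and the ends of every other edge have a common neighbor between them. Terrain VGs are persistent~\cite{AEK,ES}, but Ameer, Gibson-Lopez, Krohn, Soderman, and Wang~\cite{AGKSW} found a persistent graph that no terrain realizes. Their proof shows that a graph can place incompatible demands on the $x$-coordinates. So a lower bound for persistent graphs would not by itself say anything about terrains, and we will have to supply coordinates.

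For the upper bounds we need only a weaker property, which holds for all simple polygons (Lemma~\ref{lem:weakX}).
\begin{itemize}
\item \textbf{Weak X-property:} if $a'<a<b<c<d<d'$ and $\{a,c\}$, $\{b,d\}$, $\{a,d'\}$, $\{a',d\}$ are all edges, then so is $\{a,d\}$.
\end{itemize}
Intuitively, the first two edges keep one side of the boundary away from the segment $\overline{p_ap_d}$, and the last two keep the other side away. This is a special case of Ghosh's condition on blocking vertices~\cite{Ghosh88}, and of the obstructions used by Davies et al.~\cite{DKMW}.

\subsection{Our contribution}

Our main result is that visibility has no implicit representation, even on terrains.

\begin{theorem}\label{thm:labels}
Every labeling scheme for the VGs of $n$-vertex terrains, or of $n$-vertex simple polygons, uses $\Omega(\log^2 n/\log\log n)$ bits. There is a scheme with $O(\log^2 n)$ bits for all graphs with the weak X-property. These include the persistent graphs and the VGs of terrains and simple polygons.
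\end{theorem}

\begin{corollary}\label{cor:igc}
The induced subgraphs of terrain VGs form a hereditary factorial class with no implicit representation, and so do the terrain-like graphs. A graph that contains every $n$-vertex terrain VG as an induced subgraph has $n^{\Omega(\log n/\log\log n)}$ vertices.
\end{corollary}

To our knowledge, these are the first counterexamples to the Implicit Graph Conjecture among classes that had been studied for their own sake. Our second result settles the size of clique covers, improving both bounds of~\cite{AAAS}.

\begin{theorem}\label{thm:covers}
Every $n$-vertex graph with the weak X-property, and hence the VG of every $n$-vertex simple polygon, has a clique cover of size $O(n\log^2 n)$. There are $n$-vertex terrains and simple polygons for which every clique cover has size $\Omega(n\log^2 n)$.
\end{theorem}

For the lower bound on labels, we build terrains from tiny clusters of vertices, one for each vertex of a hypercube of dimension $\Theta(\log n)$. Along each edge of the hypercube we can prescribe any monotone pattern of visibility, independently of the other edges. We choose these patterns at random, in $\Theta(\log n/\log\log n)$ rounds of increasing precision. The choices of a round can be recovered from each of many disjoint sets of labels, so they are stored many times over. Each round then costs $\Omega(\log n)$ bits per label.

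\subsubsection*{Organization of the paper}
Section~\ref{sec:build} constructs the terrains, and Section~\ref{sec:lower} proves that they need long labels. Section~\ref{sec:upper} contains the upper bounds. Section~\ref{sec:cover} gives the lower bound for clique covers, and Section~\ref{sec:conc} lists some open problems. One calculation is deferred to the appendix.

\section{Reconstructing terrains from staircases}\label{sec:build}

Write $[m]=\{1,\ldots,m\}$. A set $F\subseteq[m]\times[m]$ is a \emph{staircase} if $(p,q)\in F$ implies $(p',q')\in F$ for all $p'\le p$ and $q'\ge q$.

Let $L\geq 1$ and $N=2^L$. A \emph{link} is a pair $(i,j)$ with $0\le i<j<N$ such that the binary expansions of $i$ and $j$ differ in exactly one place. Let $E$ be the set of links, so that $|E|=LN/2$. If $(i,j)$ is a link with $j=i+2^h$, its \emph{center} is the unique multiple $c$ of $2^h$ with $i<c\le j$. This is an odd multiple of $2^h$.

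We begin with a frame of $N$ points in convex position. Fix $m\ge1$, and put
\[
K=m+1,\qquad M=2K^m .
\]
Let $\nu(i)$ be the exponent of the largest power of two that divides $i$. For a large number $W$, define the points $Q_i=(x_i,y_i)$ by
\[
Q_0=(0,0),\qquad Q_i=Q_{i-1}+W^{\nu(i)}\,(1,M^i)\quad(1\le i<N).
\]
The slopes $M^i$ increase, so these points form a strictly convex chain. For a link $e=(i,j)$ with center $c$, let $S_e$ be the segment $\overline{Q_iQ_j}$ and let $\sigma_e$ be its slope. For $q\in[m]$, define $\lambda_{e,q}\in(0,1)$ and $x_{e,q}$ by
\begin{equation}\label{eq:lambda}
\frac{\lambda_{e,q}}{1-\lambda_{e,q}}=M^{c-j}K^{-q},
\qquad
x_{e,q}=x_i+\lambda_{e,q}(x_j-x_i).
\end{equation}

\begin{lemma}\label{lem:frame}
Let $e$ be a link with center $c$, and let $q\in[m]$. As $W\to\infty$ we have $\sigma_e\to M^c$. For all large $W$ we have $x_{c-1}<x_{e,q}<x_c$, and on the vertical line $x=x_{e,q}$ the segment $S_e$ is strictly below every other segment $S_{e'}$ that meets this line.
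\end{lemma}

The proof is in Appendix~\ref{app:frame}. The lemma says that all $LN/2$ segments appear on their lower envelope. Matou\v{s}ek and Valtr~\cite{MV} showed that segments with $N$ endpoints can have an envelope of this complexity. We need the additional fact that $S_e$ is lowest at all of the widely spread positions in~\eqref{eq:lambda}. Each link then has $m$ places where a blocker can be put without disturbing any other link, and this is enough to cut out any staircase.

\begin{lemma}\label{lem:realize}
Suppose that a staircase $F_e\subseteq[m]\times[m]$ is given for every link $e$. There is a terrain with $(2+L/2)Nm$ vertices, among them distinct vertices $a_{i,p}$ and $b_{i,p}$ for $0\le i<N$ and $p\in[m]$, such that for every link $e=(i,j)$,
\[
a_{i,p}\text{ sees }b_{j,q}\iff (p,q)\in F_e .
\]
When $(p,q)\notin F_e$, some vertex between the two is strictly above $\overline{a_{i,p}b_{j,q}}$.
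\end{lemma}

\begin{proof}
For a link $e$ with center $c$, put $\kappa_e=\sigma_e/M^c$. By Lemma~\ref{lem:frame}, $\kappa_e\to1$. Fix $W$ so large that the conclusions of that lemma hold for all $e$ and $q$, and that
\begin{equation}\label{eq:kappa}
\kappa_e(m-1)<m\qquad\text{and}\qquad \kappa_e>1-K^{-m}\qquad\text{for all }e\in E.
\end{equation}
For a small $\epsilon>0$, let
\[
a_{i,p}=Q_i+(\epsilon p,\,0),\qquad b_{j,q}=Q_j+(0,\,\epsilon M^jK^q).
\]
For a link $e=(i,j)$, call the segment $\overline{a_{i,p}b_{j,q}}$ \emph{required} if $(p,q)\in F_e$, and \emph{forbidden} otherwise.

Fix $e=(i,j)$ with center $c$, fix $q$, and write $\lambda=\lambda_{e,q}$. On the line $x=x_{e,q}$, the height of $\overline{a_{i,p'}b_{j,q'}}$ minus the height of $S_e$ is
\[
\epsilon\bigl(\lambda M^jK^{q'}-(1-\lambda)\sigma_ep'\bigr)+O(\epsilon^2)
=\epsilon(1-\lambda)M^c\,\phi(p',q')+O(\epsilon^2),
\]
where $\phi(p',q')=K^{q'-q}-\kappa_ep'$. Suppose that $(p,q)\notin F_e$ and $(p',q')\in F_e$. Since $F_e$ is a staircase, we have $q'>q$ or $p'<p$. By~\eqref{eq:kappa},
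\[
\phi(p',q')-\phi(p,q)\ \ge\
\begin{cases}
K-1-\kappa_e(m-1)>0 &\text{if } q'>q,\\
K^{-m}-1+\kappa_e>0 &\text{if } p'<p.
\end{cases}
\]
So if $\epsilon$ is small, then on this line each forbidden segment of $e$ that ends at $b_{j,q}$ is strictly below each required segment of $e$. By Lemma~\ref{lem:frame}, it is also strictly below each required segment of another link that meets the line. We may therefore choose a point $z_{e,q}$ on the line that is strictly above these forbidden segments and strictly below all required segments that meet the line. The numbers $x_{e,q}$ are distinct, because two different segments $S_e$ cannot both be strictly lowest on the same line.

Finally, move each $b_{j,q}$ to the left by $\eta(m-q)$, where $\eta>0$ is small enough to preserve all of these strict inequalities. The points $a_{i,p}$, $b_{j,q}$, and $z_{e,q}$ now have distinct $x$-coordinates. Our terrain is the chain through them from left to right.

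Every forbidden segment passes strictly below some $z_{e,q}$. It remains to check that a required segment $\overline{a_{i,p}b_{j,q}}$ passes strictly above each vertex between its ends. For the points $z_{e',q'}$ this holds by construction. For the vertices near $Q_t$ with $i<t<j$, it follows from strict convexity when $\epsilon$ is small. For $a_{i,p'}$ with $p'>p$, it holds because the segment has positive slope. For $b_{j,q'}$ with $q'<q$, it holds when $\eta$ is small, because $b_{j,q'}$ was directly below $b_{j,q}$ before the move. No other vertices lie between the ends.
\end{proof}

The lemma says nothing about the remaining pairs of vertices, and we will not need to know whether they see each other.

\section{Terrains that have no short labels}\label{sec:lower}

We now choose the staircases. Let $r\ge1$, $k=4r$, and $m=k^r$. We identify $[m]$ with the set $[k]^r$ of words of length $r$, in lexicographic order.

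For every link $e$ and every word $u$ over $[k]$ of length less than $r$, including the empty word, choose a sign $\xi_e(u)\in\{-1,+1\}$ uniformly and independently. For a word $u=u_1\cdots u_t$ with $t\le r$, let $f_e(u)\in\mathbb{Z}^t$ be the word whose $s$-th letter is
\[
u_s+\xi_e(u_1\cdots u_{s-1}).
\]
If two words of equal length first differ in position $s$, then their images first differ in position $s$, and in the same direction. So $f_e$ preserves lexicographic order, and
\[
F_e=\{(p,q)\in[k]^r\times[k]^r \;:\; q\ge f_e(p)\text{ lexicographically}\}
\]
is a staircase. For each outcome of the signs, fix a terrain given by Lemma~\ref{lem:realize}.

\begin{lemma}\label{lem:entropy}
Suppose that, in each of these terrains, the vertices $a_{i,p}$ and $b_{j,q}$ have $\ell$-bit labels from which one fixed decoder determines visibility. Then $\ell\ge Lr/8$.
\end{lemma}

\begin{proof}
The labels are functions of the signs, so they are random variables. For a word $w$ over $[k]$ of length at most $r$, let $\Lambda_w$ be the list of the labels of all vertices $a_{i,p}$ and $b_{i,p}$ such that $p$ ends in $w$. The list is indexed by the names of these vertices, which do not depend on the signs.

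Call a word \emph{inner} if all of its letters lie in $\{2,\ldots,k-1\}$. For $0\le t<r$, let $Z_t$ be the list of the signs $\xi_e(u)$ with $e\in E$ and $u$ an inner word of length $t$. Write $Z_{<t}=(Z_0,\ldots,Z_{t-1})$. Then $Z_t$ is independent of $Z_{<t}$, and its Shannon entropy is
\[
H(Z_t)=|E|(k-2)^t .
\]

We claim that for \emph{every} word $w$ of length $r-t$, the list $Z_t$ is determined by $\Lambda_w$ and $Z_{<t}$. Let $e=(i,j)$ be a link and let $u$ be an inner word of length $t$. The prefixes of $u$ are inner, so $Z_{<t}$ determines $f_e(u)$. The letters of $f_e(u)$ lie in $[k]$, since $u$ is inner. Consider the concatenations
\[
p=uw,\qquad q=f_e(u)\,w .
\]
Both end in $w$, so $\Lambda_w$ contains the labels of $a_{i,p}$ and $b_{j,q}$. The words $q$ and $f_e(p)$ agree in their first $t$ letters. The next letter of $q$ is $w_1$, and the next letter of $f_e(p)$ is $w_1+\xi_e(u)$. Hence $a_{i,p}$ sees $b_{j,q}$ if and only if $\xi_e(u)=-1$. The decoder therefore reveals $\xi_e(u)$, which proves the claim.

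By the claim and the chain rule, every word $w$ of length $r-t$ satisfies
\begin{equation}\label{eq:chain}
H(\Lambda_w\mid Z_{<t})=|E|(k-2)^t+H(\Lambda_w\mid Z_{<t+1}).
\end{equation}
For $0\le t\le r$, define
\[
\Phi_t=\sum_{w\in[k]^{r-t}}H(\Lambda_w\mid Z_{<t}).
\]
If $w'$ has length $r-t-1$, then $\Lambda_{w'}$ is made up of the $k$ lists $\Lambda_{sw'}$ with $s\in[k]$. Conditional entropy is subadditive, so summing~\eqref{eq:chain} over $w$ gives
\[
\Phi_t\ \ge\ k^{r-t}|E|(k-2)^t+\Phi_{t+1}
\ =\ m|E|\Bigl(1-\frac2k\Bigr)^t+\Phi_{t+1}
\ \ge\ \frac{m|E|}{2}+\Phi_{t+1}.
\]
The last step uses $(1-2/k)^t\ge1-2r/k=1/2$. Since $\Phi_r\ge0$, we get $\Phi_0\ge rm|E|/2$. On the other hand, $\Phi_0$ is a sum of $m$ terms, each the entropy of $2N$ labels, so $\Phi_0\le2Nm\ell$. Thus $\ell\ge r|E|/(4N)=Lr/8$.
\end{proof}

Charging a message once for each disjoint group of packets that determines it is the idea behind the lower bound for priority encoding transmission of Albanese et al.~\cite{PET}. A related recursion underlies the lower bound of Gavoille et al.~\cite{GPPR} for distance labels in trees.

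\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:labels}]
For large $n$, take
\[
L=\Bigl\lfloor\frac{\log n}{3}\Bigr\rfloor,\qquad r=\Bigl\lfloor\frac{\log n}{3\log\log n}\Bigr\rfloor .
\]
Then $N\le n^{1/3}$ and $m=(4r)^r\le(\log n)^r\le n^{1/3}$, so our terrains have fewer than $n$ vertices. Appending vertices on the right does not change visibility among the old ones, so we may pad each terrain to exactly $n$ vertices. By Lemma~\ref{lem:entropy},
\[
\ell\ \ge\ \frac{Lr}{8}\ =\ (1-o(1))\,\frac{\log^2 n}{72\log\log n}.
\]

For polygons, pad to $n-1$ vertices and join both ends to a point high above the middle of the terrain. Required segments lie in the resulting polygon. Forbidden segments pass strictly below a vertex of the terrain, so they leave it. Lemma~\ref{lem:entropy} applies as before.
\end{proof}

We remark that labels made of a few real numbers do not work either, if the decoder is algebraic. So terrain VGs cannot all be represented as intersection graphs of segments, of disks, or of any other fixed semialgebraic family of shapes.

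\begin{proposition}\label{prop:real}
Fix $\delta\geq 1$ and a Boolean combination $\Psi$ of finitely many polynomial inequalities on $\mathbb{R}^\delta\times\mathbb{R}^\delta$. There is a terrain whose vertices cannot be mapped into $\mathbb{R}^\delta$ so that two distinct vertices see each other exactly when their images satisfy $\Psi$.
\end{proposition}

\begin{proof}
We use the theorem of Warren, in the form of Pollack and Roy~\cite{PR}: if $s\ge v\ge2$, then $s$ polynomials of degree at most $\Delta$ in $v$ real variables take at most $(O(\Delta s/v))^v$ sign patterns. Apply Lemma~\ref{lem:realize} with $m=1$. All $2^{LN/2}$ patterns of visibility occur among the pairs $(a_{i,1},b_{j,1})$ with $(i,j)\in E$. If every terrain could be mapped as stated, these patterns would be determined by the signs of $O(LN)$ fixed polynomials of bounded degree in $2N\delta$ variables. These take only $2^{O(N\log L)}$ sign patterns, a contradiction for large $L$.
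\end{proof}

\section{Labels and covers from the weak X-property}\label{sec:upper}

We first check that the results of this section apply to polygons. No general position is assumed.

\begin{lemma}\label{lem:weakX}
The VG of a simple polygon $P$ has the weak X-property.
\end{lemma}

\begin{proof}
Take $a'<a<b<c<d<d'$ with the four given edges. Two segments in $P$ whose ends alternate along the boundary must meet. So $\overline{p_ap_c}$ and $\overline{p_bp_d}$ share a point $x$, and $\overline{p_dp_{a'}}$ and $\overline{p_{d'}p_a}$ share a point $x'$. If $x$ is on the line through $p_a$ and $p_d$, then $\overline{p_ap_d}\subseteq\overline{p_ax}\cup\overline{xp_d}\subseteq P$. The same holds for $x'$, so assume that neither is on this line.

Boundary points seen from $x$ in distinct directions appear around $x$ in their boundary order (see~\cite{GhoshBook}). If $x\ne p_c$, then $p_c,p_d,p_a$ appear counter-clockwise around $x$, with $p_c$ opposite to $p_a$. If $x=p_c$, then $x\ne p_b$, and $p_d,p_a,p_b$ appear counter-clockwise, with $p_b$ opposite to $p_d$. In both cases the triangle $x\,p_d\,p_a$ is oriented counter-clockwise. The same argument for the cyclic sequence $d,d',a',a$ shows that $x'p_a\,p_d$ is oriented counter-clockwise. Hence $x$ and $x'$ are on opposite sides of the line, and the quadrilateral $p_a\,x\,p_d\,x'$ contains $\overline{p_ap_d}$. Its boundary lies in $P$, and $P$ has no holes, so $\overline{p_ap_d}\subseteq P$.
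\end{proof}

For the rest of this section, $G$ is a graph on $\{0,\ldots,n-1\}$ with the weak X-property. By appending isolated vertices we may assume that $n$ is a power of two. Halving the vertex set repeatedly gives a complete binary tree, whose nodes we call \emph{blocks}. The leaves are single vertices, and every other block $B$ has a left half $B^-$ and a right half $B^+$.

A vertex $v\in B$ is \emph{active at $B$} if it has a neighbor in the other half of $B$. Its \emph{span} $I_B(v)$ is the smallest interval that contains all such neighbors. The span of an inactive vertex is empty. The next lemma is a combinatorial form of the divide-and-conquer step in~\cite{AAAS}; see~\cite{CY} for the terrain-like case.

\begin{lemma}\label{lem:span}
Vertices $a\in B^-$ and $d\in B^+$ are adjacent if and only if $d\in I_B(a)$ and $a\in I_B(d)$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose that it holds, and write $I_B(d)=[a',b]$ and $I_B(a)=[c,d']$. If $a\in\{a',b\}$ or $d\in\{c,d'\}$, then $a$ and $d$ are adjacent by the definition of a span. Otherwise $a'<a<b<c<d<d'$, and the weak X-property applies.
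\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:labels}]
Label each vertex with its index and with its spans in the $\log n$ non-leaf blocks that contain it. This takes $O(\log^2 n)$ bits. The decoder finds the smallest block that contains both indices and applies Lemma~\ref{lem:span}.
\end{proof}

Covering the edges of each block on their own gives a clique cover of size $O(n\log^3 n)$. To save a factor of $\log n$, we use the fact that vertices which were active together at a smaller block behave in an orderly way at a larger one.

Let $a\in B^-$ be active at $B$. We define a block $U$ with $a\in U\subseteq B^-$, called the \emph{home} of $a$ at $B$. Suppose that $a$ has a neighbor to the right of $B$, and that there is a block $U\subseteq B^-$ such that $a\in U^-$ and $a$ is active at $U$. Then the home is the largest such $U$. In all other cases the home is the leaf $\{a\}$. The \emph{drop} $g_B(a)$ is the number of levels from $B$ down to the home. Homes and drops of active vertices of $B^+$ are defined in the same way, with left and right exchanged. Note that the weak X-property is unchanged when the order is reversed.

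\begin{lemma}\label{lem:home}
\begin{enumerate}
\item For each vertex $v$, the sum of $g_B(v)$ over the blocks $B$ at which $v$ is active is at most $4\log n$.
\item Let $\Gamma$ be the set of active vertices of $B^-$ with a given home $U$. The neighbors in $\Gamma$ of any $d\in B^+$ are consecutive in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B_1\subset\cdots\subset B_s$ be the blocks at which $v$ is active and lies in the left half, and let $B_0=\{v\}$. For $1\le t<s$, the home of $v$ at $B_t$ is $B_{t-1}$, so these drops add up to at most $\log n$. The drop at $B_s$ is also at most $\log n$. The blocks that have $v$ in their right half contribute at most another $2\log n$.

(2) This is trivial if $U$ is a leaf. Otherwise let $a'<a<b$ be in $\Gamma$, and let $d$ be adjacent to $a'$ and $b$. Then $\Gamma\subseteq U^-$, and $a$ has a neighbor $c\in U^+$ and a neighbor $d'$ to the right of $B$. We have $a'<a<b<c<d<d'$, so $a$ is adjacent to $d$.
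\end{proof}

Call a bipartite graph \emph{convex} if one side is ordered so that every vertex of the other side has consecutive neighbors. A convex graph with $s$ vertices has a cover by bicliques of size $O(s\log s)$. Indeed, build a balanced binary tree on the ordered side, split each neighborhood into $O(\log s)$ maximal subtrees, and form one biclique for each subtree.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:covers}]
It suffices to cover the edges of $G$ by convex bipartite subgraphs that have $O(n\log n)$ vertices in total. Fix a non-leaf block $B$, and omit it from subscripts. We cover the edges $\{a,d\}$ with $a\in B^-$, $d\in B^+$, and $g(a)\le g(d)$. The other edges between the halves are handled symmetrically.

For each block $U\subseteq B^-$, lying $t$ levels below $B$, we take two bipartite subgraphs of $G$. Both use only vertices that are active at $B$, and each contains all edges of $G$ between its two sides.
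\begin{itemize}
\item[(A)] One side consists of the vertices $a$ whose home is contained in $U$. The other consists of the vertices $d\in B^+$ such that $g(d)\ge t$ and $U$ is a maximal block contained in $I(d)$.
\item[(B)] One side consists of the vertices $a$ whose home is $U$. The other consists of the vertices $d\in B^+$ such that $g(d)\ge t$ and $U$ contains an endpoint of $I(d)$.
\end{itemize}
In (A) we always have $a\in I(d)$. By Lemma~\ref{lem:span}, $a$ and $d$ are then adjacent exactly when $d\in I(a)$, so this graph is convex. The graph in (B) is convex by Lemma~\ref{lem:home}(2).

Let $\{a,d\}$ be an edge with $g(a)\le g(d)$, and let $U_0$ be the home of $a$. Since $a\in I(d)$, the intervals $U_0$ and $I(d)$ meet. If $U_0\subseteq I(d)$, then the edge lies in graph (A) of the maximal block $U$ with $U_0\subseteq U\subseteq I(d)$. Otherwise $U_0$ contains an endpoint of $I(d)$, and the edge lies in graph (B) of $U_0$.

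A vertex $a\in B^-$ belongs to at most $g(a)+1$ of these graphs. On each level, at most two blocks are maximal in $I(d)$, and at most two contain an endpoint of $I(d)$. So a vertex $d\in B^+$ belongs to at most $4g(d)$ of the graphs. By Lemma~\ref{lem:home}(1), the total over all blocks $B$ is $O(\log n)$ for each vertex.
\end{proof}

The same decomposition gives the counting bound needed for Corollary~\ref{cor:igc}. It also follows from the exact count in~\cite{FR}.

\begin{lemma}\label{lem:count}
At most $2^{O(n\log n)}$ graphs on $\{0,\ldots,n-1\}$ have the X-property.
\end{lemma}

\begin{proof}
By the X-property, active vertices $a\in B^-$ and $d\in B^+$ are adjacent exactly when $d\ge\min I_B(a)$ and $a\le\max I_B(d)$. We encode these minima with $O(n\log n)$ bits. The maxima are symmetric.

First record which vertices are active at which blocks. This takes $n\log n$ bits and determines all homes. Now fix $B$, and suppose that $a<b$ in $B^-$ have the same home $U$. Then $a$ has a neighbor in $U^+$, which lies to the right of $b$. So every neighbor of $b$ in $B^+$ is a neighbor of $a$, and $\min I_B(a)\le\min I_B(b)$.

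Sort the active vertices of $B^-$ by $\min I_B$, breaking ties by index. Vertices with a common home appear in order of index, so the sequence of homes determines the sorted list. The home of $a$ takes $2g_B(a)$ bits, namely a direction bit and a stop bit for each step down from $B$. The nondecreasing sequence of minima takes at most $|B|$ further bits. By Lemma~\ref{lem:home}(1), the total over all blocks is $O(n\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:igc}]
Both classes are hereditary, and the first is contained in the second. Allowing all $n!$ orderings in Lemma~\ref{lem:count} shows that both are factorial. Both contain all terrain VGs, so Theorem~\ref{thm:labels} rules out an implicit representation. Finally, a graph on $s$ vertices that contains every $n$-vertex terrain VG as an induced subgraph gives a scheme with $\lceil\log s\rceil$ bits, in which each vertex is labeled by its image.
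\end{proof}

\section{A terrain that has no small clique cover}\label{sec:cover}

For $p,q\in[t]^2$, write $p\preceq q$ if $p_1\le q_1$ and $p_2\le q_2$. We realize this relation on a terrain, and then show that it is expensive to cover.

\begin{lemma}\label{lem:dominance}
There is a terrain with $4t^2$ vertices, among them $a_p$ and $b_q$ for $p,q\in[t]^2$, such that $a_p$ sees $b_q$ if and only if $p\preceq q$. When $p\not\preceq q$, some vertex between the two is strictly above $\overline{a_pb_q}$.
\end{lemma}

\begin{proof}
Going from left to right along the parabola $y=x^2$, place the points $a_p$ in nondecreasing order of $p_1$, and then the points $b_q$ in nondecreasing order of $q_2$. Just to the right of $a_p$, a segment $\overline{a_pb_q}$ is higher when $b_q$ is farther to the right. So there are points arbitrarily close to $a_p$, on its right, that are strictly above these segments when $q_2<p_2$ and strictly below them when $q_2\ge p_2$. Add one such point for each $p$. In the same way, just to the left of each $b_q$ add a point that is strictly above $\overline{a_pb_q}$ when $p_1>q_1$ and strictly below it when $p_1\le q_1$.

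If the new points are close enough to their partners, then by strict convexity each is strictly below every other segment $\overline{a_pb_q}$ whose $x$-range contains it. The chain through all $4t^2$ points is the desired terrain.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:covers}]
Take the terrain of Lemma~\ref{lem:dominance} with $t=\lfloor\sqrt{n-1}/2\rfloor$. Pad it to $n$ vertices, or close it to an $n$-vertex polygon, as in Section~\ref{sec:lower}. For $p\preceq q$, give the edge $\{a_p,b_q\}$ the weight
\[
\frac{1}{(q_1-p_1+1)(q_2-p_2+1)},
\]
and give all other edges weight zero. For $t\ge3$, the total weight is
\[
\Bigl(\sum_{s=1}^{t}\frac{t+1-s}{s}\Bigr)^2\ \ge\ t^2(\ln t-1)^2 .
\]

Hilbert's inequality~\cite{HLP} states that the matrix $\bigl(1/(\alpha+\beta+1)\bigr)_{\alpha,\beta\ge0}$ has operator norm at most $\pi$. Its Kronecker square therefore has norm at most $\pi^2$. Let $X,Y\subseteq[t]^2$ be nonempty sets such that $p\preceq q$ for all $p\in X$ and $q\in Y$, and let $z$ be the coordinatewise maximum of $X$. Then $\alpha=z-p$ and $\beta=q-z$ are nonnegative, and the weight of $\{a_p,b_q\}$ is
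\[
\frac1{(\alpha_1+\beta_1+1)(\alpha_2+\beta_2+1)} .
\]
Applying the norm bound to the indicator vectors of $z-X$ and $Y-z$, we see that the edges between $X$ and $Y$ have total weight at most
\[
\pi^2\sqrt{|X||Y|}\ \le\ \frac{\pi^2}{2}\bigl(|X|+|Y|\bigr).
\]

The edges of positive weight in a clique come from at most one such pair $(X,Y)$. Those in a biclique come from at most two such pairs, on disjoint sets of vertices. Hence a clique or biclique with $s$ vertices covers weight at most $\pi^2s/2$. Every clique cover therefore has size at least $2t^2(\ln t-1)^2/\pi^2=\Omega(n\log^2 n)$.
\end{proof}

\section{Conclusions and open problems}\label{sec:conc}

The VG of a terrain can be written down with $O(\log n)$ bits per vertex. We have shown that this information cannot be distributed among the vertices so that each pair decides visibility on its own. Almost a full extra factor of $\log n$ is needed, and one such factor suffices for all simple polygons. For clique covers, the cost per vertex is $\Theta(\log^2 n)$ in the worst case.

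Our two bounds on labels still differ by a factor of $\log\log n$. The loss arises because each round discards the words that are not inner, which forces the alphabet to be at least as large as the number of rounds. Which bound is the right one? Our terrains also have very unevenly spaced $x$-coordinates. Do the VGs of evenly spaced terrains, that is, of time series, have an implicit representation? Finally, can the method of Section~\ref{sec:lower} be adapted to the intersection graphs of segments or disks? The proof of Proposition~\ref{prop:real} shows that these classes cannot support independent choices on all links, so a different construction would be needed.

\appendix

\section{The calculation for Lemma~\ref{lem:frame}}\label{app:frame}

Recall that the step from $Q_{t-1}$ to $Q_t$, which we call step $t$, has width $W^{\nu(t)}$ and slope $M^t$. All limits below are taken as $W\to\infty$, with $L$ and $m$ fixed.

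Let $e=(i,j)$ have center $c$, and write $R=2^h=j-i$ and $\lambda=\lambda_{e,q}$. Then $c-R\le i<c\le j<c+R$. Step $c$ has width $W^h$. Every other step $t$ with $c-R<t<c+R$ has width at most $W^{h-1}$. The steps $c-R$ and $c+R$, if they exist, have width at least $W^{h+1}$.

Apply the affine map
\[
(x,y)\ \longmapsto\ W^{-h}\bigl(x-x_{c-1},\ \ y-y_{c-1}-M^c(x-x_{c-1})\bigr),
\]
which preserves vertical lines and the order along them. The images of $Q_{c-R},\ldots,Q_{c-1}$ tend to $(0,0)$, and the images of $Q_c,\ldots,Q_{c+R-1}$ tend to $(1,0)$. Hence $\sigma_e\to M^c$, and the image of the point of $S_e$ on the line $x=x_{e,q}$ tends to $(\lambda,0)$. In particular, $x_{c-1}<x_{e,q}<x_c$ for large $W$.

Now let $e'=(i',j')$ be another link whose segment meets this line. Then $i'<c\le j'$, and there are three cases.

\medskip\noindent\textbf{Case 1: $j'\ge c+R$.}
By convexity, $S_{e'}$ lies on or above $\overline{Q_{c-1}Q_{c+R}}$ at $x=x_{e,q}$. The slope of this chord tends to $M^{c+R}$, since step $c+R$ is much wider than the other steps that it spans. So the height of its image tends to $\lambda(M^{c+R}-M^c)>0$, while the height of the image of $S_e$ tends to $0$.

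\medskip\noindent\textbf{Case 2: $i'<c-R$.}
Here $S_{e'}$ lies on or above $\overline{Q_{c-R-1}Q_c}$ at $x=x_{e,q}$. The slope of this chord tends to $M^{c-R}$, so the height of its image tends to $(1-\lambda)(M^c-M^{c-R})>0$.

\medskip\noindent\textbf{Case 3: $c-R\le i'<c\le j'<c+R$.}
The binary expansions of $i'$ and $j'$ differ in the place of value $R$, so $j'=i'+R$. For $c-R\le t<c$, write $S_t$ and $\sigma_t$ for the segment and the slope of the link $(t,t+R)$. All of these slopes tend to $M^c$.

We locate the crossing of $S_t$ and $S_{t+1}$ for $c-R\le t\le c-2$. Since $\nu(t+1)<h$, the steps $t+1$ and $t+R+1$ have the same width, say $\omega$. At $x=x_{t+1}$, the segment $S_t$ is above $S_{t+1}$ by $\omega(\sigma_t-M^{t+1})$. At $x=x_{t+R}$, it is below $S_{t+1}$ by $\omega(M^{t+R+1}-\sigma_{t+1})$. The crossing divides the interval $[x_{t+1},x_{t+R}]$ in the ratio of these two amounts. So the $x$-coordinate of its image tends to the number $\mu_t\in(0,1)$ given by
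\[
\frac{\mu_t}{1-\mu_t}=\frac{M^c-M^{t+1}}{M^{t+R+1}-M^c}.
\]
Since $t+1<c<t+R+1$ and $M\ge2$, we have
\[
\tfrac12M^{c-t-R-1}\ <\ \frac{\mu_t}{1-\mu_t}\ <\ 2M^{c-t-R-1}.
\]
On the other hand, $2\le K^q\le M/2$ and $j=i+R$, so~\eqref{eq:lambda} gives
\[
2M^{c-i-R-1}\ \le\ \frac{\lambda}{1-\lambda}\ \le\ \tfrac12M^{c-i-R}.
\]
Therefore $\mu_t<\lambda$ when $t\ge i$, and $\mu_t>\lambda$ when $t<i$. For large $W$, this means that on the line $x=x_{e,q}$ the segment $S_t$ is strictly below $S_{t+1}$ when $t\ge i$, and strictly above it when $t<i$. So $S_i=S_e$ is strictly the lowest of the segments $S_t$. This completes the proof. \qed

\end{document}
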